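# Rank-one differences in dense sets of symmetric matrices, and codes of even rank distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of symmetric $m\times m$ matrices over $\mathbb F_p$ of fixed positive density contains two matrices differing by a nonzero $xx^T$, once $m$ is large. Consequently, for every fixed field and every fixed even $d$, symmetric rank-distance $d$-codes are smaller than optimal $(d-1)$-codes by a factor tending to infinity. No additivity is assumed. Earlier bounds gained only a constant factor. The case $p=2$ solves the clique-code problem of Alon and Gowers.

## 1. Introduction

Let $A_q(m,d)$ be the largest size of a set of symmetric $m\times m$ matrices over $\mathbb F_q$ in which all nonzero differences have rank at least $d$. Put
$$M_q(m,d)=\begin{cases}q^{m(m-d+2)/2}&m-d\text{ even},\\ q^{(m+1)(m-d+1)/2}&m-d\text{ odd}.\end{cases}$$
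Schmidt [12, Theorem 4.3 and Section 5] shows that $A_q(m,d)=M_q(m,d)$ for odd $d$. For even $d$, he shows that $M_q(m,d)$ is the maximum among *additive* codes. He calls the unrestricted even case "somewhat mysterious".

**Previous results for even $d$.**

- For odd $q$, Schmidt [11, Proposition 3.7] improved the trivial bound $A_q(m,d)\le A_q(m,d-1)$ by a factor of about $q+1$.
- Cossidente, Marino and Pavese [4] improved the bounds for $d=2$. In particular, $A_q(3,2)\le1+q(q^2-1)(q^2+q+1)/2$, so $2$-codes have density at most about $1/(2q)$ for $m\ge3$.
- Codes larger than $M_q(m,d)$ were found by M. Schmidt [13], in [4], and by Messia and Zullo [9]. The last paper gives $A_q(m,2)\ge(1+2/q)M_q(m,2)$ for odd $q$ and odd $m\ge3$.

To my knowledge, for fixed $q$ and $d$, every known upper bound has order $A_q(m,d-1)$. For $q=d=2$, improving this order is a recognised open problem going back to Gowers [7] and Alon [1]. See [5, Problem 1.6], and the symmetric-difference weakening of the density polynomial Hales–Jewett conjecture in [15].

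**New results.** Let $\epsilon_p(m)$ be the largest density of a set of symmetric $m\times m$ matrices over $\mathbb F_p$ having no difference $xx^T$ with $x\neq0$.

**Theorem 1.** For every prime $p$, we have $\epsilon_p(m)\to0$ as $m\to\infty$.

**Theorem 2.** Let $q$ be a power of $p$ and let $d=2\delta\le m$. Then
$$A_q(m,d)\le \epsilon_p(m-\delta+1)\,q^{\binom\delta2}\,A_q(m,d-1).$$
In particular, $A_q(m,d)=o(A_q(m,d-1))$ for all fixed $q$ and even $d$.

For odd $q$, the same bound therefore holds for codes of quadratic forms.

**Corollary 3.** A family of graphs on $m$ vertices in which no symmetric difference of two distinct members is a clique has size $o\big(2^{\binom m2}\big)$.

In the other direction, the additive bound fails by an exponential factor.

**Proposition 4.** For $m\ge2$, we have $A_q(m,2)\ge\big(\tfrac32-\tfrac1{2q}\big)^{\lfloor(m+1)/4\rfloor}M_q(m,2)$.

The proof of Theorem 1 gives no explicit rate. It also does not give Gowers's stronger conjecture, in which one graph must contain the other.

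**Method.** A dense set without differences $xx^T$ has substantial Fourier weight on quadratic forms of bounded rank. We show that the matrix space can be fractionally tiled by smaller matrix spaces on which this component drops in rank. The tilings come from linear algebra (Section 3), a Poisson limit (Section 4) and a Gaussian limit (Section 5).

Partitioning into subspaces is an idea used in Polymath's proof of the density Hales–Jewett theorem [10]. Weyl operators, and moments indexed by isotropic subspaces, come from stabilizer theory [8]; see also [3]. Step 3 of Lemma 14 follows the approach of [2, 8]. Conditions (P1) and (R1) below are in the spirit of global hypercontractivity [6].

## 2. Packings

Fix a prime $p$. Write $\mathbb F=\mathbb F_p$, $\chi(a)=e^{2\pi ia/p}$, $V=\mathbb F^m$ and $n=p^m$. Let $S_m$ be the space of symmetric matrices, with uniform probability measure $\mu$. Norms of functions on $S_m$ use $\mu$.

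We work with sequences of objects along which $m\to\infty$, and suppress the index. Other parameters are fixed unless stated otherwise. A limit statement proved for all sequences holds uniformly.

Besides the method of moments, we use two standard results. Write $\mathrm{En}(Y)$ for the number of solutions of $y_1+y_2=y_3+y_4$ in $Y$.

- **Warning's second theorem.** A system of $h$ homogeneous quadratic equations on a finite $\mathbb F$-vector space is satisfied by a proportion at least $p^{-2h}$ of its vectors.
- **The Balog–Szemerédi–Gowers and Freiman–Ruzsa theorems** (see [14]). If a subset $Y$ of an $\mathbb F$-vector space has $|Y|=O(N)$ and $\mathrm{En}(Y)\gg N^3$, then some subspace $K$ has $|K|=O(N)$ and $|K\cap Y|\gg N$.

Let the columns of $X$ be a basis of a $k$-dimensional subspace $W\le V$, and put $S(W)=\{XMX^T:M\in S_k\}$. A coset $F=B+S(W)$ is a *$k$-flat* with *direction* $W$. We identify it with $S_k$ by $M\mapsto B+XMX^T$. This identification preserves flats and differences of the form $xx^T$.

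A system $\nu$ of nonnegative weights on flats has *mass* and *density*
$$|\nu|=\sum_F\nu(F),\qquad \varphi_\nu=\sum_F\nu(F)\,1_F/\mu(F).$$
It is a *packing* if $\varphi_\nu\le1$. In that case $\sum_F\nu(F)\mathbb E_Fh\le\mathbb Eh$ for all $h\ge0$. Replacing each flat of a packing by a packing of that flat gives a packing. We say that certain flats *tile* if they support packings of mass $1-o(1)$.

**Lemma 5.** Suppose $\nu$ is supported on flats of dimension at most $l$, and $\|\varphi_\nu-1\|_1\le\eta^2\le1$. Then some packing $\nu'\le\nu$ has $|\nu|-|\nu'|=O_l(\eta)$.

*Proof.* The integral of $\varphi_\nu$ over $\{\varphi_\nu>1+\eta\}$ is at most $2\eta$. Hence the flats meeting this set have total weight at most $2\eta|S_l|$. Delete them and divide the remaining weights by $1+\eta$. ∎

Consider a class of objects $\omega$ on the spaces $S_m$, with restrictions $\omega_F$ to flats. Suppose numbers $D(\omega)\ge0$ and $\theta(\omega)\in[0,1]$ are given, and that every packing satisfies
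$$\theta(\omega)\le1-|\nu|+\sum_F\nu(F)\theta(\omega_F).\tag{1}$$
Usually $1-\theta(\omega)$ will be the largest mass of a packing by $k$-flats that are "good" for $\omega$. Then (1) holds provided flats good for $\omega_F$ are good for $\omega$.

**Lemma 6.** Suppose every sequence with $D(\omega)=O(1)$ has a subsequence satisfying one of the following.

**(A)** $\theta(\omega)\to0$.

**(B)** There is $c>0$ such that, for every $l$, there are packings by $l$-flats of mass $1-o(1)$ with $\sum_F\nu(F)D(\omega_F)\le D(\omega)-c+o(1)$.

Then $\theta(\omega)\to0$ for every sequence with $D(\omega)=O(1)$.

*Proof.* Fix $\eta>0$ and put $\gamma=\limsup_m\sup_\omega(\theta(\omega)-\eta D(\omega))$. It suffices to show $\gamma\le0$.

If $\gamma>0$, a sequence attaining $\gamma$ has bounded $D$ and no subsequence satisfying (A). Pass to a subsequence satisfying (B). Choose $l$ so that $\theta\le\gamma+\eta c/2+\eta D$ for all objects on $S_l$. Then (1) gives $\theta(\omega)-\eta D(\omega)\le\gamma-\eta c/2+o(1)$, a contradiction. ∎

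Now let $B\in S_m$ be uniform, and let $F',F''$ be the $k$-flats through $B$ with independent uniform directions. Let $Z_0(B)$ and $Z(F)$ be statistics with values in fixed Polish spaces.

**Lemma 7.** Suppose $(Z_0(B),Z(F'),Z(F''))$ converges in distribution to $(Z_0,Z',Z'')$, where $Z',Z''$ are conditionally i.i.d. given $Z_0$. Let $\mathcal O$ be an open set. Suppose that for each $\eta>0$ there is $\Omega\ge0$ with
$$\mathbb E[\Omega(Z')\mid Z_0]=1,\qquad \mathbb E[\Omega(Z')1_{Z'\notin\mathcal O}]\le\eta.$$
Then the $k$-flats with $Z(F)\in\mathcal O$ tile.

*Proof.* Choose a bounded continuous $\Omega_1\ge0$, vanishing off $\mathcal O$, with $\mathbb E|\Omega(Z')-\Omega_1(Z')|\le2\eta$. Put $h(Z_0)=\mathbb E[\Omega_1(Z')\mid Z_0]$. Choose a bounded continuous $h_1$ with $\|h-h_1\|_2\le\eta$.

The weights $\nu(F)=\Pr(F'=F)\,\Omega_1(Z(F))$ have density $\varphi(B)=\mathbb E[\Omega_1(Z(F'))\mid B]$. Evaluating $h_1$ at $Z_0(B)$, we have
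$$\mathbb E(\varphi-h_1)^2=\mathbb E\big[(\Omega_1(Z(F'))-h_1)(\Omega_1(Z(F''))-h_1)\big]\longrightarrow\|h-h_1\|_2^2 .$$
Also $\lim\mathbb E|h_1-1|\le3\eta$. Thus $\limsup\|\varphi-1\|_1\le4\eta$. Apply Lemma 5 and let $\eta\to0$. ∎

## 3. Tilings adapted to a subspace

Give $\mathbb V=V\oplus V$ the symplectic form $[(v,w),(v',w')]=v\cdot w'-v'\cdot w$. Give $\mathbb V^j=\mathbb F^j\otimes\mathbb V$ the sum of these forms, and write its elements as $y=(v_i,w_i)_{i\le j}$.

The subspace $L_B=\{(v,Bv):v\in V\}$ equals its orthogonal complement. Any $h$ independent vectors of $\mathbb V$ all lie in $L_B$ with probability $O(n^{-h})$.

Let $K\le\mathbb V^j$. Call $B+S(W)$ *$K$-good* if there is $e\in\mathbb F^j\setminus\{0\}$ such that, for every $x\in W$, some $y\in K$ satisfies
$$v_i\in W^\perp,\qquad w_i-Bv_i=e_ix\qquad(1\le i\le j).$$
This does not depend on the base point $B$.

**Proposition 8.** If $\dim K\ge jm-O(1)$, then for every $k$ the $K$-good $k$-flats tile.

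*Proof.* Use induction on $j$, and define $\theta(K)$ using $K$-good $k$-flats. For an $l$-flat $F$ parametrised by $B,X$, set
$$K_F=\{(X^Tv_i,\xi_i)_i:\ y\in K,\ w_i-Bv_i=X\xi_i\text{ for all }i\}.$$
Flats that are $K_F$-good are $K$-good. By rank–nullity,
$$\dim K_F\ge\dim K-j(m-l)-\dim(K\cap L_B^j).\tag{2}$$

Put $\gamma(s)=\limsup_m\max\{\theta(K):\dim K\ge jm-s\}$ and $\gamma=\sup_{s\ge0}\gamma(s)$. We show that $\gamma(s)\le(1-c)\gamma$, where $c=p^{-2jk^2}$. This forces $\gamma=0$.

Shrinking $K$ cannot decrease $\theta$, so take a sequence with $\dim K=jm-s$ and $\theta(K)\to\gamma(s)$. We may assume
$$|K\cap(U\otimes\mathbb V)|=o(n^{\dim U})\quad\text{for all }0<U<\mathbb F^j.\tag{3}$$
Otherwise induction, applied to such an intersection along a subsequence, gives $\gamma(s)=0$.

Group the elements $y\in K$ by the least $U$ with $y\in U\otimes\mathbb V$. The components of $y$ span a space of dimension $\dim U$, so (3) gives
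$$\mathbb E|K\cap L_B^j|=O(1).\tag{4}$$

Let $Y_B=K\cap(\mathbb V\oplus L_B^{j-1})$ and $Z_B=K^\perp\cap(0\oplus L_B^{j-1})$. Duality gives $|Y_B|=np^{-s}|Z_B|$. We claim that
$$\mathbb E|Z_B|^k=1+o(1).\tag{5}$$
If $U\le0\oplus\mathbb F^{j-1}$ has dimension $i>0$, then
$$|K^\perp\cap(U\otimes\mathbb V)|=n^{2i}|K\cap(U^\perp\otimes\mathbb V)|/|K|=o(n^i).$$
Choose $z^1,\dots,z^k\in K^\perp\cap(0\oplus\mathbb V^{j-1})$ successively. Suppose the components of $z^a$ add $i_a$ dimensions to the span of the earlier components. Then $z^a$ lies in one of $O(1)$ cosets of spaces $U\otimes\mathbb V$ as above, with $\dim U=i_a$. So it has $o(n^{i_a})$ choices if $i_a>0$, and $O(1)$ choices otherwise. The tuple lies in $Z_B^k$ with probability $O(n^{-\sum i_a})$. Nonzero tuples therefore contribute $o(1)$, proving (5).

For $\mathbf y=(y^1,\dots,y^k)\in K^k$, let $W_{\mathbf y}$ be the orthogonal complement of all the $v_i^a$. The set $\{B:\mathbf y\in Y_B^k\}$ is a union of cosets of $S(W_{\mathbf y})$. On each coset the vectors $x^a=w_1^a-Bv_1^a$ are constant.

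Call a coset *successful* if $x^1,\dots,x^k$ are independent and lie in $W_{\mathbf y}$. Partition each successful coset into flats with direction $\langle x^1,\dots,x^k\rangle$. These are $K$-good, with $e=(1,0,\dots,0)$. Partition the other cosets into $l$-flats.

Give each piece $F$ weight $(np^{-s})^{-k}\mu(F)$, and sum over $\mathbf y$. The density is $|Z_B|^k\ge1$. By (5) and Lemma 5, removing mass $o(1)$ leaves a packing of mass $1-o(1)$.

For fixed $B$, the conditions $v_i^a\cdot x^b=0$ are $jk^2$ homogeneous quadratic equations on $Y_B^k$. They hold for a proportion at least $c$. For uniform $\mathbf y\in Y_B^k$, the $x^a$ are independent uniform samples from a space of size $|Y_B|/|K\cap L_B^j|$. By (4), this size tends to infinity in probability. Hence successful cosets carry mass at least $c-o(1)$.

Fix $\varepsilon>0$. By (2) and (4), there is $s'$, independent of $l$, such that the $l$-flats with $\dim K_F<jl-s'$ have mass at most $\varepsilon$. For large $l$, the remaining $l$-flats have $\theta(K_F)\le\gamma+\varepsilon$. Packing them gives $\gamma(s)\le(1-c)(\gamma+\varepsilon)+\varepsilon$. ∎

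## 4. Tilings adapted to rare events

Fix $t\in\mathbb F^j$, with $t=0$ if $p$ is odd. Let $\operatorname{dg}B\in V$ be the diagonal of $B$. For $y\in\mathbb V^j$, define
$$\mathcal E_y=\{B:Bv_i+t_i\operatorname{dg}B=w_i\text{ for all }i\}.$$
When $p=2$, note that $z\cdot\operatorname{dg}B=z^TBz$ and $\operatorname{dg}(XMX^T)=X\operatorname{dg}M$.

Let $\mathcal Y\subseteq\mathbb V^j$. Call a flat $F$ *$\mathcal Y$-good* if $X^Tv_1,\dots,X^Tv_j$ are dependent for every $y\in\mathcal Y$ whose event $\mathcal E_y$ meets $F$. Subflats of good flats are good.

**Proposition 9.** If $|\mathcal Y|=O(n^j)$, then for every $k$ the $\mathcal Y$-good $k$-flats tile. The same holds simultaneously for any fixed number of such families, each with its own $j$ and $t$.

*Proof.* We first record an estimate. If $h$ vectors $(v_\alpha,t_\alpha)\in V\oplus\mathbb F$ are independent, then for any $w_\alpha$,
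$$\Pr(Bv_\alpha+t_\alpha\operatorname{dg}B=w_\alpha\text{ for all }\alpha)=O(n^{-h}).\tag{6}$$
To see this, choose a basis $z_1,\dots,z_m$ whose first $h$ vectors span a space containing every $v_\alpha$. Pairing the equations with the $z_\beta$, $\beta>h$, gives $h(m-h)$ independent linear conditions on $B$.

Matrices act on tuples by taking linear combinations of their components. Without changing the good flats, we may *reduce* $\mathcal Y$ so that:

- each member has independent $v_i$ and a nonempty event;
- no distinct members satisfy $y'=Ay$ with $A$ invertible and $At=t$.

Then $n^{-j}\le\mu(\mathcal E_y)=O(n^{-j})$. Put $D(\mathcal Y)=\sum_y\mu(\mathcal E_y)$.

If $\mathcal E_y$ meets $F$, then $w_i-Bv_i-t_i\operatorname{dg}B=X\xi_i$ for some $\xi_i$. The intersection is the event of $(X^Tv_i,\xi_i)_i$. Let $\mathcal Y_F$ be a reduction of the family of these tuples. Flats good for $\mathcal Y_F$ are good for $\mathcal Y$, and every packing satisfies $\sum\nu(F)D(\mathcal Y_F)\le D(\mathcal Y)$.

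The simultaneous assertion follows from the assertion for one family. Tile by large flats good for the first family. By Markov's inequality, the other restricted families have bounded $D$ outside a small mass of flats. Continue inside those flats.

For one family, use induction on $j$ and Lemma 6. Assume that no subsequence satisfies (B). We prove (A) along a subsequence.

**Step 1: removing structure.** Suppose $\mathcal Y'\subseteq\mathcal Y$ and the $\mathcal Y'$-good $l$-flats tile for every $l$. Those packings satisfy $\sum\nu(F)D(\mathcal Y_F)\le D(\mathcal Y)-D(\mathcal Y')$. Hence $|\mathcal Y'|=o(n^j)$. This applies along any subsequence.

Let $A$ be an $i\times j$ matrix of rank $i$, where $0<i<j$. Let $\mathcal Y'$ be the union of the fibres of $y\mapsto Ay$ on $\mathcal Y$ that have size at least $\varepsilon n^{j-i}$. Then $|A\mathcal Y'|=O(n^i)$. Flats good for $A\mathcal Y'$, with parameter $At$, are good for $\mathcal Y'$. So induction gives $|\mathcal Y'|=o(n^j)$.

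Let $\varepsilon\to0$ slowly and delete all these members. Their events meet only mass $o(1)$ of any packing by $k$-flats. We may therefore assume:

**(P1)** For every such $A$, the fibres of $y\mapsto Ay$ on $\mathcal Y$ have size $o(n^{j-i})$, uniformly.

We next prove:

**(P2)** $\mathrm{En}(\mathcal Y)=o(n^{3j})$.

Otherwise, along a subsequence, a subspace $K$ has $|K|=O(n^j)$ and $|K\cap\mathcal Y|\gg n^j$. By Proposition 8, the $K^\perp$-good $(l+1)$-flats tile. Take such a flat $F$, with its vector $e$. Given $x\in W$, let $y'\in K^\perp$ be a corresponding element. If $y\in K$ and $B\in F\cap\mathcal E_y$, then
$$0=[y,y']=\sum_ie_iv_i\cdot x-\sum_it_i\,v_i'\cdot\operatorname{dg}B.$$
The last sum is constant on $F$. So the functional $x\mapsto\sum e_iv_i\cdot x$ on $W$ is the same for all such $y$. Partition $F$ into $l$-flats whose direction lies in its kernel. These are good for $K\cap\mathcal Y$, a contradiction.

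We also have:

**(P3)** For $e\neq0$, the fibres of $y\mapsto\sum e_iv_i$ on $\mathcal Y$ have size $o(n^j)$, uniformly.

For $j\ge2$ this follows from (P1). For $j=1$, a fibre of size $\varepsilon n$ lies in a coset of a subspace of size $n$. It has energy at least $\varepsilon^4n^3$, so (P2) applies.

**Step 2: a Poisson limit.** Choose $B$ uniformly. Independently choose a uniform $m\times2k$ matrix $X$ of full column rank, with column space $W$. Say that $y$ has *position* $\tau=(\xi,u)$ if
$$w_i-Bv_i-t_i\operatorname{dg}B=X\xi_i,\qquad X^Tv_i=u_i\qquad(1\le i\le j).$$
Let $N(\tau)$ count the members with position $\tau$. There are finitely many positions, and each mean is bounded. Pass to a subsequence on which the means converge.

We claim that the $N(\tau)$ converge jointly to independent Poisson variables. By the method of factorial moments, it suffices to show
$$\sum_{y^1,\dots,y^s\text{ distinct}}\Pr(y^a\text{ has position }\tau_a\text{ for all }a)=\prod_a\mathbb EN(\tau_a)+o(1).\tag{7}$$
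Index the $js$ components of a tuple by $\alpha$, grouped into $s$ blocks. By (P3), only $o(n^{js})$ tuples have dependent $v_\alpha$.

*Tuples with independent $v_\alpha$.* Extend the $v_\alpha$ to a basis and pair the equations with that basis. Expand in characters the equations obtained by pairing with the $v_\beta$. The probability in (7) becomes
$$(p^{-2kjs}+o(1))\,n^{-js}\sum_{A\in\mathcal M}\chi\Big(-\sum_{\alpha,\beta}A_{\alpha\beta}(w_\alpha\cdot v_\beta-\xi_\alpha\cdot u_\beta)\Big).$$
Here $\mathcal M$ consists of the matrices $A$ such that $\sum A_{\alpha\beta}(b_{\alpha\beta}+t_\alpha b_{\beta\beta})=0$ for every symmetric $b$. In particular, $A_{\alpha\beta}=-A_{\beta\alpha}$ for $\alpha\ne\beta$.

We may sum this expression over all of $\mathcal Y^s$, with error $o(1)$. The block-diagonal matrices $A$ give the right side of (7).

For any other $A$, choose a nonzero off-diagonal block $A'$ and fix the other $s-2$ members. What remains is a sum
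$$\sum_{y,y'\in\mathcal Y}a(y)b(y')\chi([y,A'y']),\qquad |a|=|b|=1.$$
It suffices to show that this is $o(n^{2j})$.

If $A'$ has rank $i<j$, write $[y,A'y']=[A_1y,A_2y']$ with $i\times j$ matrices of rank $i$. By (P1), the push-forwards of $a$ and $b$ have squared $\ell^2$ norms $o(n^{2j-i})$. The character table of $\mathbb V^i$ has operator norm $n^i$, which gives the bound.

If $A'$ is invertible, Hölder's inequality and Parseval's identity bound the sum by $|\mathcal Y|^{3/4}(n^{2j}\mathrm{En}(\mathcal Y))^{1/4}=o(n^{2j})$.

*Tuples with dependent $v_\alpha$.* Fix the space $R$ of linear relations among the $(v_\alpha,t_\alpha)$. There are $O(1)$ possibilities. Given $X$, each tuple has probability $O(n^{\dim R-js})$, by (6). If $R=0$, the total contribution is thus $o(1)$.

If $R\ne0$, the probability vanishes unless
$$\sum_\alpha c_\alpha y_\alpha\in0\oplus W\quad\text{for all }c\in R.\tag{8}$$
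It suffices to show that, on average over $X$, only $o(n^{js-\dim R})$ of these tuples satisfy (8).

Reorder so that the first $b$ blocks form a minimal set supporting a nonzero relation. Then $b\ge2$. Consider the relations supported on the first $a$ blocks, and let $i_a$ be the dimension of their projection to block $a$. Thus $\sum i_a=\dim R$.

Given the earlier members, (8) confines $i_a$ independent combinations of the components of $y^a$ to $O(1)$ values. By (P1), this leaves $O(n^{j-i_a})$ choices, and $o(n^{j-i_a})$ choices if $0<i_a<j$.

Since $i_a=0$ for $a<b$ and $i_b>0$, only the case $i_b=j$ remains. By minimality, the relations on the first $b$ blocks then project bijectively onto each of these blocks. Hence
$$\sum_{a\le b}A_ay^a\in(0\oplus W)^j$$
with all $A_a$ invertible. We need $o(n^{j(b-1)})$ choices for $y^1,\dots,y^b$.

If $b\ge3$, fix the right side and $y^4,\dots,y^b$. Fourier expansion and Hölder's inequality with exponents $2,4,4$ bound the number of remaining solutions by $(|\mathcal Y|\,\mathrm{En}(\mathcal Y))^{1/2}=o(n^{2j})$.

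If $b=2$, then $y^2-Ay^1=(0,X\zeta_i)_i$ for some $\zeta_i\in\mathbb F^{2k}$, where $A$ is invertible and $At=t$. Since $\mathcal Y$ is reduced, the $\zeta_i$ span a space of dimension $h\ge1$. Fix $\zeta$ and $y^1$. The number of $y^2$ that can occur for some $X$ is $o(n^h)$, by (P1) if $h<j$ and by (P3) if $h=j$. Each occurs with probability $O(n^{-h})$ over $X$. So the expected number of pairs is $o(n^j)$. This proves (7).

**Step 3: reweighting.** The two halves of $X$ define flats $F',F''$ through $B$. Their joint law differs by $o(1)$ in total variation from that in Lemma 7.

Let $Z_0(B)$ count the members whose events contain $B$. Put $Z(F)=(I,J)$. Here $I$ counts the members whose events meet $F$ and whose $v_i$ are all orthogonal to its direction, and $J$ counts the other members whose events meet $F$.

These statistics are determined by the $N(\tau)$. Indeed, $B+XMX^T\in\mathcal E_y$ exactly when $y$ has a position with $\xi_i=Mu_i+t_i\operatorname{dg}M$ for all $i$. In particular, a member with $\xi\ne0$ cannot contribute to both flats.

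The limiting mean of $N(0,u)$ does not depend on $u$. So in the limit, given $Z_0$, the members with $\xi=0$ receive independent uniform labels $u$. The two flats use different halves of these labels. Therefore $Z'$ and $Z''$ are conditionally i.i.d.

Take $\Omega=c\,1_{J=0}\,p^{jkI}$. Each member counted by $Z_0$ contributes to $I$ with probability $p^{-jk}$, and otherwise to $J$. It thus contributes a factor of mean $1$. The positions with $\xi\neq0$ contribute an independent factor of finite positive mean. For suitable $c$ we get $\mathbb E[\Omega\mid Z_0]=1$.

By Lemma 7, the flats with $J=0$ tile. They are good, which proves (A). ∎

## 5. Functions of bounded rank

The characters of $S_m$ are indexed by quadratic forms $P$ on $V$, through $\chi_P(xx^T)=\chi(P(x))$. The *rank* of $P$ is the least number of linear forms in which it can be expressed.

Let $\Delta_r(g)$ be the squared $L^2$ distance from $g$ to the span of the characters of rank less than $r$. Restriction to a flat does not increase rank. Hence every packing satisfies
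$$\sum_F\nu(F)\Delta_r(g|_F)\le\Delta_r(g).\tag{9}$$

Call a sequence $h$ *$r$-reducible* if, for all $k$ and $\varepsilon>0$, the $k$-flats with $\Delta_r(h|_F)\le\varepsilon$ tile. Suppose $h$ is $r$-reducible and $\Delta_r(g-h)=O(1)$. By (9) and the triangle inequality, for every $l$ there are packings by $l$-flats of mass $1-o(1)$ with
$$\sum_F\nu(F)\Delta_r(g|_F)\le\Delta_r(g-h)+o(1).\tag{10}$$

Let $(E,Q)$ be a quadratic space of dimension $r\ge1$ whose polar form $\beta(a,b)=Q(a+b)-Q(a)-Q(b)$ is nondegenerate. View $u\in E^m=E\otimes V$ as the linear map $x\mapsto\sum x_iu_i$. Put $\beta(u,v)=\sum_i\beta(u_i,v_i)$, and let $B$ act on the factor $V$. Define
$$q_B(u)=\sum_iB_{ii}Q(u_i)+\sum_{i<i'}B_{ii'}\beta(u_i,u_{i'}).$$
Then $\chi(q_B(u))=\chi_{Q\circ u}(B)$, and
$$q_{XMX^T}(u)=q_M(uX),\qquad q_B(u+v)=q_B(u)+q_B(v)+\beta(Bv,u).\tag{11}$$
For $\psi\in\ell^2(E^m)$, with counting measure, put
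$$G_\psi(B)=\sum_u\psi(u)\chi(q_B(u)).$$
Call $\psi$ *reducible* if $G_\psi$ is $r$-reducible.

**Proposition 10.** Every sequence with $\|\psi\|=O(1)$ is reducible.

Nonsurjective maps $u$ contribute characters of rank less than $r$. Two surjections give the same character exactly when they differ by an element of the isometry group $O(E)$. Hence $\Delta_r(G_\psi)\le|O(E)|\,\|\psi\|^2$.

### 5.1 Weyl operators

For $y=(v,w)\in E^m\oplus E^m=E\otimes\mathbb V$, define
$$(T_y\psi)(u)=\chi(\beta(w,u))\psi(u+v),\qquad\rho_\psi(y)=\langle T_y\psi,\psi\rangle.$$
Then $T_yT_{y'}=\chi(\beta(v,w'))T_{y+y'}$. Commutators are governed by the symplectic form $\beta(v,w')-\beta(v',w)$.

Suppose $K_1\le E\otimes\mathbb V$ is nondegenerate, of size $N_1^2$. By the finite Stone–von Neumann theorem, $\ell^2(E^m)\cong\mathbb C^{N_1}\otimes\mathcal H$, where the $T_y$ with $y\in K_1$ act as an orthogonal basis of unitary matrices on the first factor. Parseval's identity gives
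$$\sum_{y\in K_1}|\rho_\psi(y)|^2=N_1\sum_i\sigma_i^4\le N_1\|\psi\|^4,\tag{12}$$
where the $\sigma_i$ are the singular values of $\psi$ in this tensor product.

**Lemma 11.** Let $K\le E\otimes\mathbb V$ have radical $K_0$. Let $\Pi_a$ be the joint eigenprojections of the $T_y$ with $y\in K_0$. Then
$$\sum_{y\in K}|\rho_\psi(y)|^2\le\sqrt{|K||K_0|}\;\|\psi\|^2\max_a\|\Pi_a\psi\|^2.$$

*Proof.* Write $K=K_0\oplus K_1$. Rescale the commuting operators from $K_0$ by phases so that they form a representation. Parseval's identity on $K_0$ turns the left side into $|K_0|\sum_a\sum_{y\in K_1}|\rho_{\Pi_a\psi}(y)|^2$. Apply (12). ∎

Call $U\le E$ *isotropic* if $\beta$ vanishes on $U\times U$. Then $T$ is a representation of $U\otimes\mathbb V$. For a character $a$ of this group, its eigenprojection satisfies
$$n^{\dim U}\|\Pi_{U,a}\psi\|^2=n^{-\dim U}\sum_{y\in U\otimes\mathbb V}\overline{a(y)}\rho_\psi(y).\tag{13}$$
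Let $\lambda_\psi(U)$ be the maximum of (13) over $a$. For arbitrary $U\le E$, put
$$\pi_\psi(U)=n^{-\dim U}\sum_{y\in U\otimes\mathbb V}|\rho_\psi(y)|^2.$$
Lemma 11 gives
$$\pi_\psi(U)\le\|\psi\|^2\lambda_\psi(U\cap U^\perp).\tag{14}$$

Call a sequence $\psi$ *pseudorandom* if $\|\psi\|\le1$, $\psi(0)=o(1)$, and:

- **(R1)** $\lambda_\psi(U)=o(1)$ for every nonzero isotropic $U$;
- **(R2)** $\pi_\psi(U)=o(1)$ for every $0<U<E$;
- **(R3)** $\sum_y|\rho_\psi(y)|^3=o(n^r)$.

### 5.2 Pseudorandom sequences

Let $\psi$ be pseudorandom. For $1\le i\le s$, let $(E_i,Q_i,\psi_i)$ be either $(E,Q,\psi)$ or $(E,-Q,\overline\psi)$. The second choice is also pseudorandom. Form the orthogonal sum $\mathbf E=\bigoplus E_i$, and let $\Psi=\bigotimes\psi_i$.

A *pair* is an isotropic subspace that is the graph of a linear bijection $E_i\to E_{i'}$, with $i\ne i'$. A *matching* is a sum, possibly empty, of pairs on disjoint sets of indices. It is *perfect* if it uses all indices.

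**Lemma 12.** If $C\le\mathbf E$ is isotropic and is not a matching, then $\lambda_\Psi(C)=o(1)$.

*Proof.* Split the indices into two nonempty sets, giving $\mathbf E=E'\oplus E''$ and $\Psi=\Psi'\otimes\Psi''$. Write $C=C'\oplus C''\oplus H$, where $C'=C\cap E'$ and $C''=C\cap E''$. The space $H$ projects injectively onto subspaces $H'\le E'$ and $H''\le E''$.

Choose $a$ attaining $\lambda_\Psi(C)$. Put $\phi'=n^{\dim C'/2}\Pi_{C',a}\Psi'$, restricting $a$ as needed, and define $\phi''$ similarly. Summing (13) first over $(C'\oplus C'')\otimes\mathbb V$ and then using Cauchy–Schwarz gives
$$\lambda_\Psi(C)=n^{-\dim H}\sum_{y\in H\otimes\mathbb V}\overline{a(y)}\rho_{\phi'}(y')\rho_{\phi''}(y'')\le\sqrt{\pi_{\phi'}(H')\pi_{\phi''}(H'')}.$$
Now $H'\perp C'$ and $H'\cap C'=0$. So $C'_+=C'\oplus(H'\cap H'^\perp)$ is isotropic, and (14) yields
$$\pi_{\phi'}(H')\le\lambda_{\Psi'}(C')\lambda_{\Psi'}(C'_+).$$
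The same holds on the other side. Starting from (R1), induction on $s$ shows that all these $\lambda$-values are eventually at most $1$. Consequently,
$$\lambda_\Psi(C)^2\le\lambda_{\Psi'}(C\cap E').\tag{15}$$

Suppose now that $\lambda_\Psi(C)\not\to0$. We show by induction on $s$ that $C$ is a matching. For $s=1$ this is (R1).

For $s\ge2$, (15) and induction show that the kernel of each projection $C\to E_i$ is a matching. If some kernel is nonzero, then $C$ contains a pair $\Gamma$. Within its two summands, $\Gamma$ is its own orthogonal complement. So $C$ is the sum of $\Gamma$ and the intersection of $C$ with the remaining summands. That intersection is a matching, again by (15) and induction.

Otherwise $C$ injects into every $E_i$. By (13),
$$\lambda_\Psi(C)\le n^{-\dim C}\sum_{y\in C\otimes\mathbb V}\prod_i|\rho_{\psi_i}(y_i)|,$$
and each factor is at most $1$. If $0<\dim C<r$, Cauchy–Schwarz and (R2) make this $o(1)$. If $\dim C=r$ and $s\ge3$, Hölder's inequality and (R3) do the same. Hence $C$ is zero or a pair. ∎

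**Lemma 13.** For all $k$ and $\varepsilon>0$, a pseudorandom sequence has a subsequence along which the $k$-flats with $\operatorname{Var}_F(G_\psi)<\varepsilon$ tile.

*Proof.* Choose $B\in S_m$ and an $m\times2k$ matrix $X$ independently and uniformly. Consider the process $G_\psi(B+XMX^T)$, indexed by $M\in S_{2k}$.

Expand a mixed moment at $M_1,\dots,M_s$. Conjugated factors correspond to $(E,-Q,\overline\psi)$. Averaging over $B$ retains exactly those $u\in\mathbf E^m$ for which $\bigoplus Q_i$ vanishes on $C=\operatorname{im}u$. For such $u$, the tuple $uX$ is uniform in $C^{2k}$. The moment therefore equals
$$\sum_Ca_C\sum_{\operatorname{im}u=C}\Psi(u),\qquad a_C=\mathbb E_{c\in C^{2k}}\chi\Big(\sum_i\pm q_{M_i}(c_i)\Big).$$
Here $c_i$ is the $E_i$-component of $c$, and the minus signs mark conjugated factors.

Put $\Lambda_C=\sum_{u\in C^m}\Psi(u)$. The function $1_{C^m}$ is fixed by all $T_y$ with $y\in C\otimes\mathbb V$. Hence $|\Lambda_C|^2\le\lambda_\Psi(C)$.

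For a matching, $\Lambda_C$ factors over its pairs, with an additional factor $\psi_i(0)$ for each unused index. Together with Lemma 12, this shows that $\Lambda_C=o(1)$ unless $C$ is a perfect matching.

Perfect matchings are maximal isotropic subspaces. By Möbius inversion, the moment is therefore
$$\sum_Ca_C\Lambda_C+o(1),$$
summed over the perfect matchings on which $\bigoplus Q_i$ vanishes. Both $a_C$ and $\Lambda_C$ factor over pairs. This is Wick's formula.

Along a subsequence, the process thus converges to a process $G$ whose real and imaginary parts are jointly centred Gaussian. The case $s=2$ gives constants $\alpha,\alpha'$ with
$$\mathbb E\,G(M)\overline{G(M')}=\alpha\kappa(M-M'),\qquad\mathbb E\,G(M)G(M')=\alpha'\kappa(M-M'),$$
where $\kappa(M)=\mathbb E_{c\in E^{2k}}\chi(q_M(c))$.

If $M\in S_k\oplus0$ and $M'\in0\oplus S_k$, then $\kappa(M-M')=\kappa(M)\kappa(-M')$. So the variables $G(M)-\kappa(M)G(0)$ are jointly independent of all the $G(M')$. The restrictions of $G$ to the two copies of $S_k$ are therefore conditionally i.i.d. given $G(0)$.

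Now restrict $G$ to one copy of $S_k$, and let $G_*$ be its average there. Put
$$\kappa_0=\mathbb E_{M\in S_k}\kappa(M)=\Pr_{c\in E^k}(Q\circ c=0)>0.$$
The covariance formulas show that $G_*$ is independent of $G-G_*$. Its second moments are $\kappa_0$ times those of $G(0)$.

For small $b>0$, choose $a>0$ with $a^2\kappa_0+b^2(1-\kappa_0)=1$, and put
$$\widetilde G=aG_*+b(G-G_*).$$
The Gaussian vectors $\widetilde G$ and $G$ have the same linear support. So the law of $\widetilde G$ has a density $\Omega$ with respect to that of $G$. Since $\widetilde G(0)$ and $G(0)$ have the same law, $\mathbb E[\Omega(G)\mid G(0)]=1$. As $b\to0$, the variance of $\widetilde G$ over $S_k$ tends to zero in probability.

Both laws are invariant under the reparametrisations $M\mapsto AMA^T+M_0$ with $A$ invertible. We may therefore take $\Omega$ invariant. The matrix $X$ has full rank with probability $1-o(1)$. Apply Lemma 7, with $Z_0(B)=G_\psi(B)$ and with $Z(F)$ equal to $G_\psi|_F$ modulo reparametrisation. ∎

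### 5.3 Structured sequences

**Lemma 14.** Assume Proposition 10 in dimensions less than $r$. Let $\|\psi\|\le1$ and $\psi(0)=0$. Suppose that, along every subsequence, $\langle\psi,\phi\rangle\to0$ for all reducible $\phi$ with $\|\phi\|=O(1)$. Then there is a pseudorandom $\psi_0$ with $\|\psi-\psi_0\|=o(1)$.

*Proof.* **Step 1: (R1).** Let $U$ be isotropic with basis $e_1,\dots,e_j$. Put $t_i=Q(e_i)$, which is zero for odd $p$. The joint eigenspaces for $U\otimes\mathbb V$ are indexed by $y\in\mathbb V^j$. A vector $\phi$ in the eigenspace indexed by $y$ is supported on
$$\{u:\beta(e_i,u(x))=v_i\cdot x\text{ for all }i,x\},$$
and satisfies $\phi(u+\sum e_i\otimes z_i)=\chi(-\sum w_i\cdot z_i)\phi(u)$. On this support, (11) gives
$$q_B\Big(u+\sum e_i\otimes z_i\Big)-q_B(u)=\sum_iz_i\cdot(Bv_i+t_i\operatorname{dg}B).$$
So $G_\phi$ vanishes outside $\mathcal E_y$. Moreover, if the $X^Tv_i$ are dependent, then $uX$ is nonsurjective throughout the support. Thus $\Delta_r(G_\phi|_F)=0$ on every $\{y\}$-good flat.

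Fix $\varepsilon>0$ and start with $\psi_0=\psi$. While some nonzero isotropic $U$ has $\lambda_{\psi_0}(U)>\varepsilon$, subtract from $\psi_0$ a projection $\Pi_{U,a}\psi_0$ attaining that value. Each step lowers $\|\psi_0\|^2$ by more than $\varepsilon n^{-\dim U}$. So each $U$ is used at most $n^{\dim U}/\varepsilon$ times.

By Proposition 9, the final difference $\psi-\psi_0$ is reducible. Since $\|\psi_0\|\le\|\psi\|$,
$$\|\psi-\psi_0\|^2\le2\operatorname{Re}\langle\psi,\psi-\psi_0\rangle=o(1).$$
Let $\varepsilon\to0$ slowly. Then $\psi_0$ satisfies (R1), has $\psi_0(0)=o(1)$, and inherits the orthogonality hypothesis.

**Step 2: (R2).** For degenerate $U$, use (14) and (R1).

Suppose $U$ is nondegenerate, $0<U<E$, and $\pi_{\psi_0}(U)\gg1$ along a subsequence. Apply (12) to $\ell^2(U^m)\otimes\ell^2((U^\perp)^m)$. It gives unit vectors $\phi_1,\phi_2$ with $|\langle\psi_0,\phi_1\otimes\phi_2\rangle|\gg1$.

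Write $r_1=\dim U$ and $r_2=r-r_1$. We have $G_{\phi_1\otimes\phi_2}=G_{\phi_1}G_{\phi_2}$. On a $k$-flat, only the product of the two top-rank components can contribute in rank $r$. Hence
$$\Delta_r(G_{\phi_1\otimes\phi_2}|_F)\le|S_k|\,\Delta_{r_1}(G_{\phi_1}|_F)\,\Delta_{r_2}(G_{\phi_2}|_F).$$
By Proposition 10 in dimension $r_1$, we can tile so that the first $\Delta$-factor is arbitrarily small. The second has bounded average, by (9). Markov's inequality shows that $\phi_1\otimes\phi_2$ is reducible, a contradiction.

**Step 3: (R3).** Put $N=n^r$ and $f=|\rho_{\psi_0}|^2$. Then $f\le1$ and $\sum f\le N$. If (R3) fails, Hölder's inequality gives $\sum f^3\ge cN$ along a subsequence, for some $c>0$.

Orthogonality of the $T_y$ gives $\sum_y\rho_\phi(y)\overline{\rho_{\phi'}(y)}=N|\langle\phi,\phi'\rangle|^2$. Take $\phi=\psi_0$ and $\phi'=T_z\psi_0$. This shows that the unnormalised symplectic Fourier transform of $f$ is $Nf$. Therefore
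$$\sum_{y,y'}f(y)f(y')f(y+y')=N\sum f^3\ge cN^2.$$
The set $Y=\{f\ge c/6\}$ has size $O(N)$. Terms with an argument outside $Y$ contribute at most $cN^2/2$. So $Y$ has at least $cN^2/2$ solutions of $y+y'=y''$, and Cauchy–Schwarz gives $\mathrm{En}(Y)\gg N^3$.

Hence some subspace $K$ has $|K|=O(N)$ and $\sum_Kf\gg N$. By Lemma 11, its radical has size $|K_0|\gg N$, and some joint eigenprojection $\phi=\Pi_a\psi_0$ has $\|\phi\|\gg1$. It remains to show that $\phi$ is reducible.

Identify $E$ with $\mathbb F^r$. By Proposition 8, the $K_0$-good $(k+1)$-flats tile. On such a flat, with its vector $e\in E\setminus\{0\}$, we have $G_\phi(B+XMX^T)=G_\Phi(M)$, where
$$\Phi(u')=\sum_{uX=u'}\phi(u)\chi(q_B(u)).$$
For each $z\in\mathbb F^{k+1}$ there is $y=(v,Bv+e\otimes Xz)\in K_0$ with $vX=0$. Write $T_y\phi=\zeta\phi$. By (11),
$$\zeta\,\Phi(u')=\chi\big(\beta(e,u'(z))-q_B(v)\big)\Phi(u').$$
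So the functional $z\mapsto\beta(e,u'(z))$ is the same for all $u'$ with $\Phi(u')\ne0$.

Partition the flat into $k$-flats whose direction lies in the kernel of this functional. Every such $u'$ maps that direction into $e^\perp$. Hence $G_\phi$ has rank less than $r$ on each piece. Thus $\phi$ is reducible, contradicting $\langle\psi_0,\phi\rangle=\|\phi\|^2\gg1$. ∎

*Proof of Proposition 10.* Use induction on $r$. Call $\psi$ *pure* if it is $O(E)$-invariant and supported on surjections. Orthogonal projection onto the pure vectors changes $G_\psi$ only in ranks less than $r$. So it suffices to treat pure vectors.

For pure $\psi$, the function $G_\psi$ involves only characters of rank $r$. Moreover, for every $\phi$,
$$\langle G_\psi,G_\phi\rangle=|O(E)|\,\langle\psi,\phi\rangle.$$

Fix $k$ and $\varepsilon$. Apply Lemma 6 with $D(\psi)=\Delta_r(G_\psi)$. Let $\psi_F$ be the pure vector representing the rank-$r$ component of $G_\psi|_F$. Call a $k$-flat good if $\Delta_r(G_\psi|_F)\le\varepsilon$.

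Take a sequence with bounded $D$. Rescaling it and $\varepsilon$, assume $\|\psi\|\le1$.

Suppose that $|\langle\psi,\phi\rangle|\gg1$ along a subsequence, for some bounded reducible $\phi$. Then a suitable bounded multiple $h$ of $G_\phi$ has $\Delta_r(G_\psi-h)\le D(\psi)-c$, with $c>0$ fixed. Now (10) gives (B).

Otherwise Lemma 14 supplies a pseudorandom $\psi_0$ with $\Delta_r(G_\psi-G_{\psi_0})=o(1)$. Constants have rank $0$, so Lemma 13 and (9) give (A) along a subsequence. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Apply Lemma 6 to sets $\mathcal A\subseteq S_m$ with no nonzero difference $xx^T$. Take
$$\theta(\mathcal A)=\mu(\mathcal A),\qquad D(\mathcal A)=\sum_{r\ge1}2^{-r}\Delta_r(1_{\mathcal A})\le1.$$
This class is closed under restriction to flats, and (1) holds. It suffices to verify (B) along a subsequence when $\mu(\mathcal A)$ is bounded away from zero.

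With $f=1_{\mathcal A}$, we have
$$\frac{\mu(\mathcal A)}n=\mathbb E_{B,x}f(B)f(B+xx^T)=\sum_P|\widehat f(P)|^2\,\mathbb E_x\chi(P(x)).$$
The zero form contributes $\mu(\mathcal A)^2$.

If $P$ does not vanish on the radical of its polar form, then $\mathbb E_x\chi(P(x))=0$. Otherwise $P=Q\circ u$, where $u$ is a surjection onto a space $(E,Q)$ with nondegenerate polar form. In that case $|\mathbb E_x\chi(P(x))|=p^{-\dim E/2}$.

There are finitely many isometry types in each dimension, and $\sum|\widehat f(P)|^2\le1$. So, along a subsequence, one fixed type $E$ of dimension $r\ge1$ carries Fourier weight at least some $c>0$.

The corresponding component of $f$ is $G_\psi$ for a bounded pure $\psi$. It is $r$-reducible by Proposition 10, and $\Delta_r(f-G_\psi)\le\Delta_r(f)-c$. Use (10) for this $r$, and (9) for the other terms of $D$. This gives (B) with constant $2^{-r}c$. ∎

*Proof of Theorem 2.* Partition the symmetric matrices over $\mathbb F_q$ into cosets of those over $\mathbb F_p$. A $2$-code has density at most $\epsilon_p(m)$ in each coset. Hence $A_q(m,2)\le\epsilon_p(m)q^{\binom{m+1}2}$.

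Deleting the last $\delta-1$ rows and columns lowers rank by at most $2\delta-2$. Therefore
$$A_q(m,2\delta)\le A_q(m-\delta+1,2)\le\epsilon_p(m-\delta+1)\,q^{\binom{m-\delta+2}2}.$$
Finally,
$$\binom{m-\delta+2}2=\binom{m+1}2-(\delta-1)(m+1)+\binom\delta2,$$
while Schmidt's theorem gives $A_q(m,2\delta-1)\ge q^{\binom{m+1}2-(\delta-1)(m+1)}$. ∎

*Proof of Corollary 3.* Take the binary symmetric matrices whose off-diagonal part belongs to the family. This set has the same density as the family. Let $W$ be the space of even-weight vectors. For $0\ne x\in W$, the off-diagonal part of $xx^T$ is a clique on at least two vertices. So the set has density at most $\epsilon_2(m-1)$ in every coset of $S(W)$. ∎

*Proof of Proposition 4.* We combine the quotient and block ideas of [9] with a Hermitian code. By [4], there is a set of $(3q^2-q)/2$ Hermitian $2\times2$ matrices over $\mathbb F_{q^2}$ whose nonzero differences are invertible.

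Put $m'=\lceil m/2\rceil$. Let $\mathcal H$ consist of the Hermitian $m'\times m'$ matrices whose successive disjoint $2\times2$ diagonal blocks lie in that set. If $m'$ is odd, also require the last diagonal entry to vanish. A rank-one Hermitian matrix has a nonzero diagonal entry, so $\mathcal H$ has no rank-one difference. Its density is
$$q^{-m'}\Big(\frac32-\frac1{2q}\Big)^{\lfloor m'/2\rfloor}.$$

Choose an $m'\times m$ matrix $Z$ over $\mathbb F_{q^2}$ that is injective on $\mathbb F_q^m$. The additive map $B\mapsto ZB\overline Z^T$ sends rank-one symmetric matrices to rank-one Hermitian matrices. Thus the preimage of every translate of $\mathcal H$ is a $2$-code. By averaging, one such preimage has at least the density of $\mathcal H$.

Since $M_q(m,2)=q^{\binom{m+1}2-m'}$ and $\lfloor m'/2\rfloor=\lfloor(m+1)/4\rfloor$, the result follows. ∎
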